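\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fe}{\mathfrak{e}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator*{\Avg}{Avg}

\title{The $p$-torsion of Jacobians of trigonal curves in characteristic $p$}
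\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\geq 5$ and let $q$ be a fixed, sufficiently large power of $p$. We prove that the average size of the $p$-torsion in the class group of a trigonal curve over $\F_q$ tends to $2$ as the genus grows. This is the value predicted by the Cohen--Lenstra--Martinet heuristics, at the prime that homological stability methods exclude. We also prove that the average of $q^{a}$, where $a$ is the $a$-number, tends to $2$, so that asymptotically at least $1-\frac{1}{q-1}$ of all trigonal curves are ordinary. Both averages agree with the random $p$-divisible group model of Cais, Ellenberg and Zureick-Brown. Nevertheless, we show that the $a$-numbers of trigonal curves do not have the distribution given by that model.
\end{abstract}

\maketitle

\section{Introduction}

Over a fixed finite field $\F_q$ of characteristic $p$, what does the $p$-torsion of the Jacobian $J_C$ of a random curve $C$ of large genus look like? For torsion of order prime to $p$, much is now known in families of covers of $\P^1$, by work of Ellenberg, Venkatesh and Westerland \cite{EVW} and of Landesman and Levy \cite{LL}. Their proofs lift Hurwitz spaces to characteristic $0$ and do not apply to $p$-torsion. For the prime $p$, Cais, Ellenberg and Zureick-Brown \cite{CEZB} defined a random $p$-divisible group and asked whether Jacobians behave like it. In their model the $p$-part of $J_C(\F_q)$ has the Cohen--Lenstra distribution. The $a$-number $a(C)$, which is the dimension of the space of exact regular differentials on $C$ and vanishes exactly when $C$ is ordinary, has the distribution
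\begin{equation}\label{E:CEZB}
\Prob(a=r)=q^{-\binom{r+1}{2}}\prod_{i=1}^{\infty}(1+q^{-i})^{-1}\prod_{i=1}^{r}(1-q^{-i})^{-1}.
\end{equation}
In particular, the model gives both $\#J_C(\F_q)[p]$ and $q^{a(C)}$ the mean $2$. We answer the question for trigonal curves when $q$ is large: both means are correct, but \eqref{E:CEZB} is not.

Let $T_g$ be the set of isomorphism classes of degree $3$ covers $\pi:C\to\P^1$ over $\F_q$, with $C$ smooth, projective and geometrically integral of genus $g$. In all averages and probabilities, a cover has weight $1/\#\Aut(C/\P^1)$.

\begin{theorem}\label{T:Main}
There is an absolute constant $c_0$ such that, for every prime $p\geq5$ and every power $q\geq p^{c_0p}$ of $p$,
$$
\lim_{g\to\infty}\ \Avg_{C\in T_g}\#J_C(\F_q)[p]=2
\qquad\text{and}\qquad
\lim_{g\to\infty}\ \Avg_{C\in T_g}q^{a(C)}=2 .
$$
\end{theorem}

\begin{corollary}\label{C:Prop}
For such $q$, the lower limit as $g\to\infty$ of the proportion of ordinary curves in $T_g$ is at least $1-\frac1{q-1}$. The lower limit of the proportion with class number prime to $p$ is at least $1-\frac1{p-1}$.
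\end{corollary}

We deduce Theorem~\ref{T:Main} from a finer statement. For $j\geq0$, let $a_j(C)$ be the dimension of the space of exact regular differentials that vanish on the divisor $pj\cdot\pi^*(\infty)$, so that $a_0=a$. Let $\Sigma$ be a choice of splitting type at each of finitely many closed points of $\P^1$, and let $T_g^\Sigma\subset T_g$ consist of the covers with these splitting types.

\begin{theorem}\label{T:Fine}
Let $p$ and $q$ be as in Theorem~\ref{T:Main}. For every $\Sigma$ and every $j\geq 0$,
$$
\lim_{g\to\infty}\ \Avg_{C\in T_g^\Sigma}\#J_C(\F_q)[p]=2
\qquad\text{and}\qquad
\lim_{g\to\infty}\ \Avg_{C\in T_g^\Sigma}q^{a_j(C)}=1+q^{-2(p-1)j}.
$$
\end{theorem}

\begin{corollary}\label{C:Fail}
For such $q$ and every $j\geq0$,
$$
\liminf_{g\to\infty}\ \Prob_{C\in T_g}\bigl(a(C)>j\bigr)\geq(1-q^{1-p})\,q^{-(p-1)(2j+1)}.
$$
Hence a positive proportion of trigonal curves are not ordinary, and the distribution of $a(C)$ does not converge to \eqref{E:CEZB} along any sequence of genera.
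\end{corollary}

Our method is to describe covers by binary cubic forms $f$, and to count pairs $(f,\alpha)$ in which $\alpha\in H^1(\cO)$ is fixed or killed by Frobenius. For a given $\alpha$, this means solving $g$ equations of degree $p-1$ in about $2g$ unknowns. Deligne's theorem gives an asymptotic count for large $q$, provided that the singular locus of the system has codimension proportional to $g$. Proving this is the main work. A singular point produces an exact differential that vanishes at many ramification points or on many fibers, and we bound the locus of such differentials by moving the branch points. A sieve then removes the singular curves.

\subsection{Related Work}
Over $\mathbb{Q}$, the classical averages of this kind are those of Davenport and Heilbronn \cite{DH} for $3$-torsion in quadratic fields and of Bhargava \cite{Bh} for $2$-torsion in cubic fields. Over $\F_q(t)$, Liu, Wood and Zureick-Brown \cite{LWZB} obtained Cohen--Lenstra--Martinet moments in a large $q$ limit, and Landesman and Levy \cite{LL} obtained them for fixed large $q$. Both require the groups involved to have order prime to $q$.

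At the characteristic, Sankar \cite{San} determined the proportion of ordinary curves among Artin--Schreier curves, and among superelliptic curves of prime degree in characteristic $2$. In those families, ordinarity can be read from the ramification data. Garton, Thunder and Weir \cite{GTW} found the distribution of $a$-numbers of the curves $y^2=f(x)$ with $f$ cubefree in characteristic $3$, where the Cartier--Manin matrix is linear in $f$. Castryck, Streng and Testa \cite{CST} studied families in characteristic $2$ that carry extra rational $2$-torsion. We know of no earlier result giving either average in Theorem~\ref{T:Main}, or a positive proportion of ordinary trigonal curves, over any fixed field of characteristic at least $5$.

Datskovsky and Wright \cite{DW2} counted cubic function fields with local conditions, and Wood \cite{Wo} deduced the distribution of $\#C(\F_q)$ on $T_g$ by prescribing the fibers over $\P^1(\F_q)$. We use their count for the size of $T_g^\Sigma$. Theorem~\ref{T:Fine} shows that our averages do not change when one conditions on $\#C(\F_q)$. The strategy of combining a small singular locus with exponential bounds on Betti numbers, in order to work over a fixed large field, follows Sawin's work on short intervals \cite{Saw}.

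\section{Proof of Theorem~\ref{T:Fine}}

Throughout, $p\geq5$, $k=\overline{\F}_q$, $K=k(t)$ and $\Omega=\Omega_{\P^1}$. We identify $\cO(1)$ with $\cO(\infty)$. Dimensions are those of constructible sets over $k$. The constant in an expression $p^{O(g)}$ is always absolute.

\subsection{Counting points}
The degree of a closed subset of affine space is the sum of the degrees of its components. It is submultiplicative under intersection, and it does not grow on passing to the closure of a linear projection \cite{He}. A closed set $Y$ over $k$ has at most $\deg(Y)q^{\dim Y}$ points with coordinates in $\F_q$ \cite[Lemma 2.1]{CM}. Call a set \emph{bounded} if its closure has degree $p^{O(g)}$. Thus a set defined by $O(g)$ equations of degree $O(p)$ and any open condition is bounded, and so are its projections. A bounded set $Y$ has at most $p^{O(g)}q^{\dim Y}$ points over $\F_q$.

We use two further results. First, if $Y$ is a projective complete intersection of dimension $n$ whose singular locus has dimension at most $\sigma\leq n-2$, then the $\ell$-adic cohomology of $Y$ agrees with that of $\P^n$, as a Galois module, in degrees above $n+\sigma+1$ (Katz's appendix to \cite{Ho}; see also \cite[\S3]{GL}). Second, a subset of $\mathbb{A}^N$ defined by $\gamma$ equations of degree at most $d$ has total compactly supported Betti number at most $3(d+2)^{N+\gamma}$ \cite{Ka}.

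\begin{lemma}\label{L:Equi}
Let $T:k^N\to k^\gamma$ be given by forms over $\F_q$ of the same degree $d\geq2$. Suppose that the set where $T=0$ and $dT$ is not surjective has dimension at most $s$. Let $L$ be an affine subspace over $\F_q$ of codimension $l$, with $s+2l+4\leq N-\gamma$. Then for all $w\in\F_q^\gamma$,
$$
\bigl|\#\{x\in L(\F_q):T(x)=w\}-q^{-\gamma}\#L(\F_q)\bigr|\leq d^{O(N)}q^{(N-\gamma+s+1)/2}.
$$
\end{lemma}

\begin{proof}
Call a common zero of forms $G_1,\dots,G_\gamma$ of degree $d$ on a projective space \emph{critical} if the $dG_i$ are dependent there. Restricting to a hyperplane $x_0=0$ raises the dimension of the critical set by at most $1$ (cf.\ \cite[\S7]{FL}). Indeed, otherwise the new critical set contains a complete curve that misses the old one. Along this curve $dx_0=\sum h_i\,dG_i$ for unique sections $h_i$ of $\cO(1-d)$. These sections must vanish, which is absurd.

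The critical set of $T(x)-wz^d$ on $\P^N$ meets $z=0$ in dimension at most $s-1$, so it has dimension at most $s$. Its restrictions to the closure $\overline L$ and to $\overline L\cap\{z=0\}$ therefore have critical sets of dimension at most $s+l$ and $s+l+1$. So they define complete intersections, of dimensions $N-l-\gamma$ and $N-l-\gamma-1$. Apply the two results above to each, together with the trace formula and Deligne's bound on weights, and subtract.
\end{proof}

\subsection{Exact differentials on triple covers}
In this subsection $\pi:C\to\P^1$ is a generically \'etale cover of degree $3$ over $k$, with $C$ smooth but possibly disconnected. It is tame. Suppose that it has $b$ branch points, of which $b'$ are totally ramified, so that its discriminant has degree $\Delta=b+b'$. Tame covers deform uniquely with their branch points (see \cite{Fu}). Thus the covers with given $b$ and $b'$ are parametrized, finite-to-one, by a variety $H$ that is \'etale over the configuration space of $b$ ordered points. Dimensions of sets of covers are measured in $H$.

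Let $U=U(C)$ be the space of exact regular differentials, and let $a=\dim U$. Let $\cF\subset\pi_*\Omega_C$ be the rank $2$ bundle of differentials of trace zero. It has degree $\Delta/2-4$, and $H^0(\cF)=H^0(\Omega_C)$. The trace form is generically nondegenerate on $\cF$. So for $0\neq\eta\in U$, the kernel $\eta^\perp\subset\cF$ of $\xi\mapsto\Tr(\eta\xi)$ is a line bundle.

\begin{lemma}\label{L:Key}
Consider the pairs $(C,\eta)$ with $\eta\in U(C)$ and with $\Delta$ fixed.
\begin{enumerate}
\item They form a set of dimension at most $\Delta$.
\item For $\delta\geq0$, those with $C$ connected, $\eta\neq0$ and $\deg\eta^\perp\geq-\delta$ form a set of dimension at most $\frac{23}{24}\Delta+\delta$.
\item Those with $C$ connected and a given value of $a$ form a set of dimension at most $\Delta+1-\min(a,\lfloor\Delta/48\rfloor)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with an algebraic form of Rauch's variational formula \cite{Rau}. Let $Y$ be an irreducible locally closed set of pairs, and let $(C,\eta)$ be a general point of it, with $\eta\neq0$. Choose the coordinate $t$ so that the branch points $t_1,\dots,t_b$ are finite. A tangent vector to $Y$ moves $t_i$ to $t_i+\epsilon\dot t_i$, where $\epsilon^2=0$. The deformed cover is canonically trivial away from the $t_i$, and there the deformed differential is $\eta+\epsilon\theta$ with $\theta$ regular. The tangent vector is determined by $(\dot t_i)$ and $\theta$. The relative Cartier operator is linear over the base and kills $\eta$ on $Y$, so $\theta$ is exact. Near $t_i$ the deformed cover is a translate of $C$. Hence
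\begin{equation}\label{E:Local}
\theta_i:=\theta+\dot t_i\,d(\eta/dt)
\end{equation}
is regular above $t_i$. It is obtained by differentiating, along $Y$, the coefficients of the expansion of $\eta$ in fractional powers of $t-t_i$.

Let $\xi=du\in U$, and let $u_x$ be a regular formal primitive of $\xi$ at $x\in C$. Since $u-u_x$ is a $p$th power and $\theta$ is exact, $\Res_x(u\theta)=\Res_x(u_x\theta)$. The residue theorem and \eqref{E:Local} now give
\begin{equation}\label{E:Rauch}
\sum_i\dot t_i\,\rho_i(\eta,\xi)=0,\qquad\text{where }\rho_i(\eta,\xi)=\Res_{t_i}\bigl(\Tr(\eta\xi)/dt\bigr).
\end{equation}
The quadratic differential $\Tr(\eta\xi)$ has at most simple poles, all among the $t_i$. So it is zero exactly when all $\rho_i(\eta,\xi)$ are. The equations \eqref{E:Rauch} therefore have rank $a-a^\perp$, where $a^\perp=\dim(U\cap H^0(\eta^\perp))$. The $\dot t_i$ determine the poles of $\theta$, and so determine $\theta$ up to $U$. Hence $\dim Y\leq b+a^\perp$.

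(1) We may assume that $a\geq1$ and that $Y$ is the total space of $U$ over a locus where $a$ is constant. Then $\eta$ is general in $U$. At a ramification point, write $\eta=(\eta_0+\eta_1z+\cdots)dz$ with $z^2$ or $z^3$ equal to $t-t_i$, and expand $\xi$ likewise. Then $\rho_i$ is $\eta_0\xi_0/2$ or $(\eta_0\xi_1+\eta_1\xi_0)/3$ respectively. Suppose that $\xi\in U$ and that all $\rho_i$ vanish. As $\eta$ is general, $\xi_0=0$ at each simple ramification point, and $(\xi_0,\xi_1)$ lies in a fixed line at each total one. A differential that vanishes on the ramification divisor is a section of $\pi^*\Omega$, and so is zero. Thus $a^\perp\leq b'$ and $\dim Y\leq\Delta$.

(2) Here $\Delta=2g+4$, where $g$ is the genus of $C$. For $v\in\P^1$, let $s_v$ be the order of vanishing of $\eta$ as a section of $\cF$, and put $s=\sum s_v$. Counting zeros of $\eta$ gives $3s\leq2g-2$.

Let $n_v$ be the least order at $v$ of $\Tr(\eta\xi)$ for $\xi\in\cF_v$. If $v$ is unramified, then $n_v=s_v$. If $v$ is totally ramified, the basis $dz,\ z\,dz$ of $\cF_v$ shows that $n_v=s_v-1$. If $v$ is a simple branch point, then $\cF_v$ has the orthogonal basis $\omega^-=(dz,0)$, $\omega^+=(dt,-2dt)$, where the second entry is on the unramified sheet. The traces of their squares have orders $-1$ and $0$. Write $\eta=x\omega^-+y\omega^+$. The three conjugates of $\eta$ are distinct and nonzero because $C$ is connected, so $x,y\neq0$. We have
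$$
s_v=\min(v(x),v(y)),\qquad n_v=\min(v(x)-1,v(y)).
$$
Let $I$ be the set of simple branch points with $v(y)<v(x)$. Then $n_v=s_v$ on $I$, and $n_v=s_v-1$ at all other branch points. Therefore
\begin{equation}\label{E:Deg}
\deg\eta^\perp=\deg\cF+4+\sum n_v=g+2+s-b+\#I .
\end{equation}

Let $I_0\subset I$ be the set of points where $p$ divides both $v(y)$ and $2v(x)-1$, and let $I_1=I\setminus I_0$. Above a point $t_i\in I$ the function $\eta/dt$ is regular. So $\theta$ is regular there, and $\dot t_i$ does not occur in \eqref{E:Rauch}. The orders $v(x)$ and $v(y)$ are constant near our general point of $Y$. Hence the two coordinates of $\theta_i$ vanish to orders at least $v(x)$ and $v(y)$. The coordinates of $d(\eta/dt)$ are
$$
x'-\frac{x}{2(t-t_i)}\qquad\text{and}\qquad y' .
$$
For $t_i\in I_1$, either the first has order $v(x)-1$ or the second has order $v(y)-1$. So by \eqref{E:Local}, $\theta$ determines $\dot t_i$ for $t_i\in I_1$. The remaining $\dot t_i$ satisfy \eqref{E:Rauch} and determine $\theta$ up to $U$. Since $a^\perp\leq\deg\eta^\perp+1+\delta$, equation \eqref{E:Deg} gives
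\begin{equation}\label{E:DimY}
\dim Y\leq b-\#I_1+a^\perp\leq g+3+\delta+s+\#I_0 .
\end{equation}

To bound $\#I_0$, consider the product of the squared differences of the three conjugates of $\eta$. It is a nonzero rational section of $\Omega^{\otimes6}$. Let $o_v$ be its order at $v$ plus three times the order of the discriminant of $\pi$. Then $\sum o_v=-12+3\Delta=6g$. We have $o_v\geq6s_v$ at unramified points, and $o_v\geq6(s_v-\frac23)+6$ at totally ramified points. At a simple branch point, one difference has order $v(x)-\frac12$, and the other two have order at least $\min(v(x)-\frac12,v(y))$. So there
$$
o_v\geq2v(x)+\min\bigl(4v(x),\,4v(y)+2\bigr)\geq6s_v .
$$
For $v\in I_0$ we have $2(v(x)-v(y))\equiv1\pmod p$. As $p\geq5$, this forces $v(x)\geq s_v+3$, and hence $o_v\geq6s_v+8$. Thus $6s+8\#I_0\leq6g$, and $s+\#I_0\leq\frac34g+\frac14s\leq\frac{11}{12}g$. Now \eqref{E:DimY} gives (2).

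(3) Put $a'=\min(a,\lfloor\Delta/48\rfloor)$. By (1) we may assume $a'\geq1$. Let $Y_0$ be an irreducible set of connected covers with the given $a$. We are done unless $\dim Y_0+a\geq\frac{23}{24}\Delta+a'$. In that case, for general $C\in Y_0$, part (2) shows that the closed cone of $\eta\in U$ that are orthogonal to some nonzero regular differential has dimension at most $a-a'$. Choose a subspace $U'\subset U$ of dimension $a'$ that meets this cone only in $0$. The bilinear map $(\rho_i):U'\times U\to k^b$ has no zero divisors. Its kernel therefore misses the Segre variety, and its image spans a space of dimension at least $a+a'-1$. The spaces $U$ form a vector bundle on $Y_0$, so a tangent vector to $Y_0$ satisfies \eqref{E:Rauch} for all $\eta,\xi\in U$. Hence $\dim Y_0+a\leq b+1-a'$.
\end{proof}

\subsection{Binary cubic forms}
We now allow all finite flat covers of degree $3$. Write $\pi_*\cO_C=\cO\oplus\cE$, where $\cE$ is the part of trace zero. The $p$th power map preserves $\cE$ and induces the Frobenius $F$ on $H^1(\cE)=H^1(\cO_C)$. Covers with an isomorphism $\cE\cong\cE_{m,n}:=\cO(-m)\oplus\cO(-n)$ correspond bijectively to binary cubic forms
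$$
f\in S_{m,n}:=H^0(\Sym^3\cE_{m,n}^\vee\otimes\det\cE_{m,n}),
$$
compatibly with base change and change of basis \cite{Mi} (see also \cite[\S2]{BST}). The coefficients $f_0,\dots,f_3$ of $f$ are polynomials in $t$ of degrees at most $2m-n$, $m$, $n$ and $2n-m$. The ring of the cover $C_f$ has a basis $1,e_1,e_2$ with
$$
e_1e_2=-f_0f_3,\qquad e_1^2=-f_0f_2+f_1e_1-f_0e_2,\qquad e_2^2=-f_1f_3+f_3e_1-f_2e_2 .
$$
Hence the $p$th power map on $\cE\cong\pi_*\cO_C/\cO$ has a $2\times2$ matrix $\Phi_f$, whose entries are universal forms of degree $p-1$ in the $f_i$. We write $F_f$ for the induced map on cohomology.

Assume $1\leq m\leq n$, and put
$$
A=\dim\Aut\cE_{m,n}=\max(4,n-m+3),\qquad Z_{m,n}=\{(f,\alpha)\in S_{m,n}\times H^1(\cE_{m,n}):F_f\alpha=0\}.
$$
If $\disc f\neq0$, let $\tilde C$ be the normalization of $C_f$ over $k$, with trace zero bundle $\tilde\cE$. Let $\delta_v$ be the length of $\tilde\cE/\cE$ at $v$, and put $\delta(f)=\sum\delta_v$. The discriminant of $\tilde C$ has degree $2(m+n)-2\delta(f)$.

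Given such a pair $(f,\alpha)\in Z_{m,n}$, represent $\alpha$ by an adele $(\alpha_v)$ and write
\begin{equation}\label{E:Eta}
\alpha_v^p=u+\beta_v,\qquad \eta:=-du=d\beta_v,
\end{equation}
with $u$ a rational section of $\cE$ and each $\beta_v$ integral. Then $\eta\in U(\tilde C)$ depends only on $(f,\alpha)$, and is $p$-linear in $\alpha$. If $\eta=0$, then $u$ is a $p$th power, and so $\alpha$ maps to zero in $H^1(\tilde\cE)$.

\begin{lemma}\label{L:Sing}
\begin{enumerate}
\item On the part of $Z_{m,n}$ where $\disc f\neq0$ and $\delta(f)=\delta$, the fibers of $(f,\alpha)\mapsto(\tilde C,\eta)$ have dimension at most $A+5\delta/3$. This part has dimension at most $2(m+n)+A-\delta/3$.
\item The part of $Z_{D,D}$ where $\disc f=0$ has dimension at most $3D+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In an \'etale cubic algebra over $\F_Q((t))$ whose factors have residue degrees $d_w$, the number of orders of index $Q^i$ is the coefficient of $x^i$ in
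$$
\prod_w(1+x^{d_w})\big/\bigl((1-x^2)(1-Qx^3)\bigr)
$$
(\cite[Theorem 6.1]{DW1}; see also \cite[Lemma 3.2]{Na}). So the local orders of colength $i$ form a variety of dimension at most $\lfloor i/3\rfloor$.

To recover $(f,\alpha)$ from $(\tilde C,\eta)$, we choose the support of $\tilde\cE/\cE$, the local orders, an isomorphism with $\cE_{m,n}$, and finally $\alpha$. The last choice is unique up to an element of $\ker F$ in the image of $H^0(\tilde\cE/\cE)$. A point with $\delta_v\geq2$ thus contributes at most $1+\lfloor\delta_v/3\rfloor+\delta_v\leq5\delta_v/3$ parameters. A point with $\delta_v=1$ contributes at most one. Indeed, if it is a branch point of $\tilde C$, then it has finitely many possible positions. Otherwise $C_f$ has a node there and $F$ is bijective on $(\tilde\cE/\cE)_v$, so this summand adds nothing to $\ker F$. This proves the first claim, and the second follows from Lemma~\ref{L:Key}(1).

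(2) We have $\dim H^1(\cE_{D,D})=2D-2$, so we may assume $f\neq0$. Then $f=\ell^2\ell'$, where $\ell$ is a nowhere vanishing linear form with coefficients in $\cO(i)$, and $\ell'$ has coefficients in $\cO(D-2i)$. Put $e=\ell\wedge\ell'\in H^0(\cO(D-i))$. For given $e$, the pairs $(\ell,\ell')$ depend on at most $2i+2+\max(D-3i+1,0)\leq D+3$ parameters. This settles the case $e=0$.

The nonzero $e$ with $r$ distinct zeros depend on $r+1$ parameters. For these, the multiplication table shows that the reduced curve of $C_f$ is two copies of $\P^1$ glued along the divisor of $e$. Its $H^1(\cO)$ is $H^0(\cO_{\operatorname{div}e})/k$. This is a quotient of $H^1(\cE)$ on which $F$ has rank at least $r-1$. The total dimension is therefore at most $(D+3)+(r+1)+(2D-1-r)$.
\end{proof}

\subsection{The singular locus}
Let $D$ be large with $D\leq g$, and put
$$
\cE=\cE_{D,D},\quad \cS=\cO(D)^4,\quad S=S_{D,D}=H^0(\cS),\quad V=H^1(\cE),\quad Z=Z_{D,D}.
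$$
So $\dim S=4D+4$ and $\dim V=2D-2$. For $\alpha\in V$, the map $T_\alpha:S\to V$, $f\mapsto F_f\alpha$, is homogeneous of degree $p-1$. Let $\Crit\subset Z$ be the closed set of $(f,\alpha)$ at which $dT_\alpha$ is not surjective.

Put $c=1/(7p)$ and $r=\lfloor D/(2p)\rfloor$. Let $\cR\subset V$ be the set of classes that map to zero in $H^1(\cE(\fe))$ for some effective divisor $\fe$ of degree $r$. It is closed and has dimension at most $3r$. Both $\cR$ and $\Crit$ are bounded, as one sees by taking as extra variables an equation for $\fe$, or a nonzero functional killing the image of $dT_\alpha$.

\begin{lemma}\label{L:Crit}
The set $\Crit\setminus(S\times\cR)$ has dimension at most $(4-c)D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:Sing}, we need only treat the pairs with $\disc f\neq0$ and $\delta=\delta(f)\leq r$. With $\fe=\sum\delta_vv$ we have $\tilde\cE\subset\cE(\fe)$. Hence $H^0(\tilde\cE)=0$, so $\tilde C$ is connected. Also $\eta\neq0$, because $\alpha\notin\cR$. Choose a nonzero $h\in H^0(\cE^\vee\otimes\Omega)=V^\vee$ that kills the image of $dT_\alpha$ at $f$. Using the trace form, view $h$ as a section of $\cF(\fe)$, where $\cF$ belongs to $\tilde C$. We claim that $\Tr(h\eta)=0$.

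For $X\in\End(\cE\otimes K)$, changing the basis of $\cE\otimes K[\epsilon]$ by $1+\epsilon X$ changes $f$ to a form $f+\epsilon X\cdot f$. Since $\epsilon^p=0$, it changes $\Phi_f$ to $(1-\epsilon X)\Phi_f$. An \'etale algebra has no infinitesimal automorphisms, so $X\mapsto X\cdot f$ is injective. It is therefore an isomorphism onto $\cS\otimes K$, and we write $\dot f\mapsto X_{\dot f}$ for its inverse. Then $dT_\alpha(\dot f)$ is the class of the adele $(-X_{\dot f}\alpha_v^p)$, and so
$$
\sum_v\Res_v\Tr(h\,X_{\dot f}\alpha_v^p)=0\qquad\text{for all }\dot f\in H^0(\cS).
$$
By Serre duality and \eqref{E:Eta}, there is a rational section $\psi$ of $\cS^\vee\otimes\Omega$ such that
$$
\Tr(h\,X_{\dot f}\beta_v)-\psi(\dot f)
$$
is regular at $v$, for every $v$ and every $\dot f\in\cS_v$. If $X\in\End(\cE)_v$, then $X\cdot f\in\cS_v$ and $\Tr(hX\beta_v)$ is regular. So $X\mapsto\psi(X\cdot f)$ is a global section of $\End(\cE)^\vee\otimes\Omega=\cO(-2)^4$. Hence $\psi=0$.

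Now fix $v$, a local basis of $\cE$, and the derivation $\partial$ dual to a local parameter. The ring automorphism $1+\epsilon\partial$ shows that $X_{\partial f}$ sends each basis vector to its derivative. Hence $\partial\beta_v-X_{\partial f}\beta_v$ is integral. Since $\partial f\in\cS_v$, it follows that $\Tr(h\,\partial\beta_v)$ is regular. So $\Tr(h\eta)$ is a regular quadratic differential on $\P^1$, which proves the claim.

The claim gives $\deg\eta^\perp\geq-\delta$. By Lemmas~\ref{L:Key}(2) and~\ref{L:Sing}(1), our pairs form a set of dimension at most
$$
\tfrac{23}{24}(4D-2\delta)+\delta+4+\tfrac53\delta=\tfrac{23}{6}D+\tfrac34\delta+4 .
$$
This is at most $(4-c)D$ for large $D$, because $\delta\leq D/10$.
\end{proof}

\begin{lemma}\label{L:Bad}
Put $s=\lceil(2-c/2)D\rceil$. There is a bounded closed set $\cA$ with $\cR\subset\cA\subset V$ and $\dim\cA\leq(2-c/2)D$ such that:
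\begin{enumerate}
\item for $\alpha\notin\cA$, the fiber of $\Crit$ over $\alpha$ has dimension at most $s$;
\item the part of $Z$ over $\cA\setminus\cR$ has dimension at most $(4-c/2)D+6$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda\subset S$ be a general linear subspace of codimension $s$ over $k$. Let $\cA$ be the union of $\cR$ and the closure of the projection to $V$ of
$$
\Crit\cap\bigl((\Lambda\setminus0)\times(V\setminus\cR)\bigr).
$$
Lemma~\ref{L:Crit} bounds its dimension. The fibers of $\Crit$ are closed cones, and a cone of dimension greater than $s$ meets $\Lambda\setminus0$. This gives (1). Away from $\Crit$, the fibers of $Z\to V$ have dimension $2D+6$. Together with Lemma~\ref{L:Crit}, this gives (2).
\end{proof}

\subsection{The sieve}
Fix $\Sigma$. Fix also either $\lambda=0$ and $j\geq0$, or $\lambda=1$ and $j=0$. Put $M=q^{-2(p-1)j}$ and $\tau=c/200$, and let $g$ be large. Constants implied by $\ll$ may depend on $q$, $j$ and $\Sigma$. In sums, forms have coefficients in $\F_q$.

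The covers in $T_g$ are the smooth curves $C_f$ with $m+n=g+2$ and $1\leq m\leq n\leq2m$. (If $n>2m$, then $f_0=0$ and the cover is not integral.) For such $(m,n)$, put $W_i=H^1(\cE_{m,n}(-i))$. The $p$th power map induces $F_f:W_j\to W_{pj}$, and we set
$$
N(f)=\#\{\beta\in W_j(\F_q)\setminus0:\ F_f\beta=\lambda\beta\}.
$$
Suppose $C=C_f$ is smooth. If $\lambda=1$, Artin--Schreier theory and class field theory identify the fixed vectors of $F$ with $\Hom(J_C(\F_q),\Z/p)$, so $N(f)+1=\#J_C(\F_q)[p]$. If $\lambda=0$, let $B$ be the sheaf of exact differentials on $C$. Twisting $0\to\cO_C\to F_*\cO_C\to B\to0$ by $\pi^*\cO(-j)$ gives $N(f)+1=q^{a_j(C)}$, because Frobenius is injective on $H^1(\P^1,\cO(-j))$.

The weighted size of $T_g^\Sigma$ is $\gg q^{2g}$, by \cite[Theorem 4.3]{DW2} (see \cite[\S2]{Wo} for the translation to curves). We will prove that for each $(m,n)$,
\begin{equation}\label{E:Goal}
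\sum_{f\in S_{m,n},\ C_f\in T_g^\Sigma}\bigl(N(f)-M\bigr)\ll p^{O(g)}q^{A+(2-\tau/3)g}.
\end{equation}
Each form carries the weight $1/\#\Aut\cE_{m,n}\leq2q^{-A}$, and there are at most $g$ pairs $(m,n)$. Since $\tau=1/(1400p)$, the estimate \eqref{E:Goal} proves Theorem~\ref{T:Fine} for $q\geq p^{c_0p}$.

We will use the trivial bound
\begin{equation}\label{E:Trivial}
N(f)+1\leq p^gq^{2j}\,\#\{\alpha\in W_0(\F_q):F_f\alpha=0\}.
\end{equation}
It holds because $F_f$ has at most $p^g$ fixed vectors in $W_0$, and the kernel of $W_j\to W_0$ has dimension $2j$.

\medskip\noindent\emph{Step 1: unbalanced bundles.}
Suppose $n-m>\tau g$, so that $A>\tau g+3$. Consider the bounded set of $(f,\alpha)\in Z_{m,n}$ with $C_f$ smooth. Its dimension is at most $A+2g+5-\tau g/2$. Where $a(C_f)\leq\tau g/2$ this follows from $\dim S_{m,n}=2g+8$, and elsewhere it follows from Lemma~\ref{L:Key}(3). So \eqref{E:Trivial} gives \eqref{E:Goal}.

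\medskip
From now on $n-m\leq\tau g$. We use the previous subsection with $D=2n-m+pj$, so that $g/2\leq D\leq g/2+2\tau g$. As a space of polynomials, $S_{m,n}$ is a subspace of $S$ of codimension at most $7\tau g$. The inclusions $\cE_{D,D}\subset\cE_{m,n}(-pj)\subset\cE_{m,n}(-j)$ give surjections $V\to W_{pj}\to W_j$. Write $\bar\alpha$ for the image of $\alpha$ in $W_j$, and put $\kappa=\dim V-\dim W_j$. The image of $T_\alpha(f)$ in $W_{pj}$ is $F_f\bar\alpha$. So the condition $F_f\bar\alpha=\lambda\bar\alpha$ says that $T_\alpha(f)$ lies in a certain affine subspace of $V$, of dimension $\kappa-2(p-1)j$. Define
$$
N^*(f)=q^{-\kappa}\,\#\{\alpha\in V(\F_q)\setminus\cA:\ F_f\bar\alpha=\lambda\bar\alpha\}.
$$
If $\bar\alpha=0$, then $\alpha\in\cR$, since $D-m\leq r$. Hence $0\leq N^*\leq N$.

\medskip\noindent\emph{Step 2: replacing $N$ by $N^*$.}
Suppose that $C_f$ is smooth, $\alpha\in\cR$ and $F_f\bar\alpha=\lambda\bar\alpha$. We show that $\bar\alpha=0$. The class $\bar\alpha$ is represented by an adele $x$ that is integral for $\cE_{m,n}(\fe-j\infty)$, where $\deg\fe=r$. We have $x^p-\lambda x=u+y$, with $u$ rational and $y$ integral for $\cE_{m,n}(-pj)$. Then $u\in H^0(\cE_{m,n}(p\fe))$, which is zero because $pr<m$. As $C_f$ is normal, $x$ is integral for $\cE_{m,n}(-j)$. So $\bar\alpha=0$.

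The sum of $N-N^*$ over smooth $C_f$ is therefore at most $q^{-\kappa}\#Y(\F_q)$, where $Y$ is the bounded set
$$
Y=\{(f,\alpha)\in S_{m,n}\times(\cA\setminus\cR):F_f\bar\alpha=\lambda\bar\alpha\}.
$$
Since $T_\alpha$ is homogeneous, none of its fibers has larger dimension than $T_\alpha^{-1}(0)$. By Lemma~\ref{L:Bad}(2), $\dim Y\leq\kappa+(4-c/2)D+6$. As $(4-c/2)D\leq(2-\tau)g$, it suffices to prove \eqref{E:Goal} for $N^*$.

\medskip\noindent\emph{Step 3: sums over affine subspaces.}
Let $L\subset S_{m,n}$ be an affine subspace over $\F_q$ whose codimension in $S$ is at most $13\tau g$. This is at most $cD/4$. So by Lemma~\ref{L:Bad}(1), Lemma~\ref{L:Equi} applies to $T_\alpha$ and $L$ for every $\alpha\in V(\F_q)\setminus\cA$. Sum over these $\alpha$ and over the $q^\kappa M$ allowed values of $T_\alpha(f)$. Since $\cA$ has at most $p^{O(g)}q^{(2-c/2)D}$ points over $\F_q$, we obtain
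\begin{equation}\label{E:Sub}
\sum_{f\in L}\bigl(N^*(f)-M\bigr)\ll p^{O(g)}q^{(4-c/4)D}\leq p^{O(g)}q^{(2-17\tau)g}.
\end{equation}

\medskip\noindent\emph{Step 4: imposing smoothness.}
Let $P$ be a closed point of $\P^1$, with residue field $\F_P$. Let $L_P$ be the space of forms divisible by $P$. For $x\in\P^1(\F_P)$, let $L_{P,x}$ be the space of forms that have $P^2\mid f_0$ and $P\mid f_1$ in a local basis in which $x=(1:0)$. By the criterion of Davenport and Heilbronn \cite{DH} (see \cite[\S3]{BST}), $C_f$ is singular above $P$ exactly when $f$ lies in one of these spaces. A nonzero binary cubic has at most one multiple root. So the indicator function of this condition is
$$
\chi_P=1_{L_P}+\sum_x\bigl(1_{L_{P,x}}-1_{L_{P,x}\cap L_P}\bigr).
$$
This is a signed sum of at most $q^{2\deg P}$ indicators of subspaces, each of codimension at most $5\deg P$. Put
$$
\chi(f)=\sum_{\deg\fe\leq\tau g}\mu(\fe)\prod_{P\mid\fe}\chi_P(f),
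$$
where $\fe$ runs over the effective divisors on $\P^1$ over $\F_q$ and $\mu$ is the M\"obius function.

For smooth $C_f$, the condition $\Sigma$ says that $f$ lies in a union of residue classes modulo a fixed divisor. Let $S^\Sigma\subset S_{m,n}$ be this union. Applying \eqref{E:Sub} to $\ll q^{3\tau g}$ affine subspaces gives
$$
\sum_{f\in S^\Sigma}\chi(f)\bigl(N^*(f)-M\bigr)\ll p^{O(g)}q^{(2-14\tau)g}.
$$

It remains to compare $\chi$ with the indicator function of smoothness. They agree if $\disc f\neq0$ and $\delta(f)\leq\tau g$. They also agree if $\disc f=0$. In that case every $\chi_P(f)$ is $1$, and $\chi(f)=0$ because $\sum\mu(\fe)z^{\deg\fe}=(1-z)(1-qz)$.

For the remaining forms, $\tau g<\delta(f)\leq g+2$ and $|\chi(f)|\leq2^{g+2}$. These are the forms of nonzero discriminant that satisfy
$$
\det(\iota)f=f'\circ\iota
$$
for some $f'\in S_{m',n'}$ and some $\iota:\cE_{m,n}\to\cE_{m',n'}$ with $\det\iota\neq0$, where $m',n'\geq0$ and $m'+n'<m+n-\tau g$. So the part of $Z_{m,n}$ over them is bounded. By Lemma~\ref{L:Sing}(1) it has dimension at most $A+2g+4-\tau g/3$. By \eqref{E:Trivial}, these forms contribute $\ll p^{O(g)}q^{A+(2-\tau/3)g}$. This proves \eqref{E:Goal}, and hence Theorems~\ref{T:Fine} and~\ref{T:Main}. \qed

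\subsection{The corollaries}\label{S:Cor}
Corollary~\ref{C:Prop} is Markov's inequality for $q^{a(C)}-1$ and $\#J_C(\F_q)[p]-1$.

For Corollary~\ref{C:Fail}, write $\pi_*B=\bigoplus\cO(d_i)$. This bundle has rank $3(p-1)$, and
$$
a_j(C)=\sum_i\max(0,d_i+1-j).
$$
In particular, $a_j>0$ implies $a>j$. The Cartier operator gives a perfect alternating pairing $B\otimes B\to\Omega_C$ \cite[\S4]{Ray}. By duality, the multiset of the $d_i$ is invariant under $d\mapsto-2-d$. The trace splits off the exact differentials of $\P^1$, so $\pi_*B=\cO(-1)^{p-1}\oplus\cB$ with $\cB$ of rank $2(p-1)$. Hence at most $p-1$ of the $d_i$ are nonnegative, and $a_j\leq a_{j+1}+p-1$. It follows that
$$
q^{a_j}-1\leq q^{p-1}\,1_{a_j>0}+q^{p-1}(q^{a_{j+1}}-1).
$$
Averaging and applying Theorem~\ref{T:Fine} for $j$ and $j+1$ gives the stated lower bound. Under \eqref{E:CEZB}, the probability that $a>j$ is $O(q^{-(j+1)(j+2)/2})$. This is smaller than our lower bound when $j$ is large. \qed

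\section{Further Directions and Conjectures}

Our argument needs $q$ to be large, in order to overcome the Betti numbers. It also reaches only first moments, since fixing two classes in $H^1(\cO)$ would use up all the coefficients of $f$. In particular, we have not proved that the proportion of ordinary trigonal curves has a limit.

Section~\ref{S:Cor} does suggest a value for that limit. The bundle $\cB(1)$ is a symplectic bundle on $\P^1$ whose rank $2(p-1)$ does not grow with $g$, and $C$ is ordinary exactly when this bundle is trivial. Garton, Thunder and Weir \cite{GTW} model hyperelliptic curves in characteristic $3$ by random lattices of rank $2$. The analogous guess here is the following.

\begin{conjecture}
Let $q$ be any power of a prime $p\geq5$. As $g\to\infty$, each symplectic bundle of rank $2(p-1)$ on $\P^1$ occurs as $\cB(1)$, for $C\in T_g$, with limiting probability inversely proportional to the order of its automorphism group. In particular, the proportion of ordinary trigonal curves tends to
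$$
\prod_{i=1}^{p-1}(1-q^{1-2i}).
$$
\end{conjecture}

The product comes from the Siegel mass formula. For $G=\mathrm{Sp}_{2(p-1)}$, the total mass of $G$-bundles on $\P^1$ is $q^{-\dim G}\prod_{i=1}^{p-1}(1-q^{-2i})^{-1}(1-q^{1-2i})^{-1}$, and the trivial bundle has mass $q^{-\dim G}\prod_{i=1}^{p-1}(1-q^{-2i})^{-1}$. The probability of $a=0$ in \eqref{E:CEZB} equals $\prod_{i\geq1}(1-q^{1-2i})$, so the conjectured value is a truncation of the one in \cite{CEZB}. For covers of higher degree the rank of the corresponding bundle grows, and one may hope to recover \eqref{E:CEZB} as the degree tends to infinity.

\begin{thebibliography}{99}

\bibitem{Bh} M.~Bhargava, The density of discriminants of quartic rings and fields, \textit{Ann. of Math.} (2) \textbf{162} (2005), 1031--1063.

\bibitem{BST} M.~Bhargava, A.~Shankar and J.~Tsimerman, On the Davenport--Heilbronn theorems and second order terms, \textit{Invent. Math.} \textbf{193} (2013), 439--499.

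\bibitem{CM} A.~Cafure and G.~Matera, Improved explicit estimates on the number of solutions of equations over a finite field, \textit{Finite Fields Appl.} \textbf{12} (2006), 155--185.

\bibitem{CEZB} B.~Cais, J.~S.~Ellenberg and D.~Zureick-Brown, Random Dieudonn\'e modules, random $p$-divisible groups, and random curves over finite fields, \textit{J. Inst. Math. Jussieu} \textbf{12} (2013), 651--676.

\bibitem{CST} W.~Castryck, M.~Streng and D.~Testa, Curves in characteristic 2 with non-trivial 2-torsion, arXiv:1402.3241.

\bibitem{DW1} B.~Datskovsky and D.~J.~Wright, The adelic zeta function associated to the space of binary cubic forms. II. Local theory, \textit{J. Reine Angew. Math.} \textbf{367} (1986), 27--75.

\bibitem{DW2} B.~Datskovsky and D.~J.~Wright, Density of discriminants of cubic extensions, \textit{J. Reine Angew. Math.} \textbf{386} (1988), 116--138.

\bibitem{DH} H.~Davenport and H.~Heilbronn, On the density of discriminants of cubic fields. II, \textit{Proc. Roy. Soc. London Ser. A} \textbf{322} (1971), 405--420.

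\bibitem{EVW} J.~S.~Ellenberg, A.~Venkatesh and C.~Westerland, Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields, \textit{Ann. of Math.} (2) \textbf{183} (2016), 729--786.

\bibitem{Fu} W.~Fulton, Hurwitz schemes and irreducibility of moduli of algebraic curves, \textit{Ann. of Math.} (2) \textbf{90} (1969), 542--575.

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, Connectivity and its applications in algebraic geometry, Lecture Notes in Math. \textbf{862}, Springer, 1981, 26--92.

\bibitem{GTW} D.~Garton, J.~L.~Thunder and C.~Weir, The distribution of $a$-numbers of hyperelliptic curves in characteristic three, arXiv:2403.00120.

\bibitem{GL} S.~R.~Ghorpade and G.~Lachaud, \'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields, \textit{Mosc. Math. J.} \textbf{2} (2002), 589--631.

\bibitem{He} J.~Heintz, Definability and fast quantifier elimination in algebraically closed fields, \textit{Theoret. Comput. Sci.} \textbf{24} (1983), 239--277.

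\bibitem{Ho} C.~Hooley, On the number of points on a complete intersection over a finite field, with an appendix by N.~M.~Katz, \textit{J. Number Theory} \textbf{38} (1991), 338--358.

\bibitem{Ka} N.~M.~Katz, Sums of Betti numbers in arbitrary characteristic, \textit{Finite Fields Appl.} \textbf{7} (2001), 29--44.

\bibitem{LL} A.~Landesman and I.~Levy, Homological stability for Hurwitz spaces and applications, arXiv:2503.03861.

\bibitem{LWZB} Y.~Liu, M.~M.~Wood and D.~Zureick-Brown, A predicted distribution for Galois groups of maximal unramified extensions, \textit{Invent. Math.} \textbf{237} (2024), 49--116.

\bibitem{Mi} R.~Miranda, Triple covers in algebraic geometry, \textit{Amer. J. Math.} \textbf{107} (1985), 1123--1158.

\bibitem{Na} J.~Nakagawa, On the relations among the class numbers of binary cubic forms, \textit{Invent. Math.} \textbf{134} (1998), 101--138.

\bibitem{Rau} H.~E.~Rauch, Weierstrass points, branch points, and moduli of Riemann surfaces, \textit{Comm. Pure Appl. Math.} \textbf{12} (1959), 543--560.

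\bibitem{Ray} M.~Raynaud, Sections des fibr\'es vectoriels sur une courbe, \textit{Bull. Soc. Math. France} \textbf{110} (1982), 103--125.

\bibitem{San} S.~Sankar, Proportion of ordinarity in some families of curves over finite fields, arXiv:1904.12173.

\bibitem{Saw} W.~Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields, \textit{Duke Math. J.} \textbf{170} (2021), 997--1026.

\bibitem{Wo} M.~M.~Wood, The distribution of the number of points on trigonal curves over $\F_q$, arXiv:1108.2526.

\end{thebibliography}
\end{document}
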